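# Uniqueness of Stokes and solitary waves, and the oscillations of the almost-highest wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a symmetric irrotational gravity wave, monotone from crest to trough, is determined by its flux, the period of its velocity potential and the fluid speed at its crest. This holds at every amplitude and depth, including solitary and extreme waves. We then prove the asymptotic law of Longuet-Higgins and Fox: the wave speed oscillates infinitely often as the extreme wave is approached. In deep water we prove the same for the energy and find the Morse index up to a bounded error.

## 1. Results

Take gravity equal to 1 and use the complex potential $\zeta=s+i\psi$ as independent variable. Half a wave occupies $R=(0,L)\times(-h,0)$, with the crest at $0$. Here $h\in(0,\infty]$ is the flux and $2L\in(0,\infty]$ is the period of the potential. The physical position $z$ satisfies $dz/d\zeta=e^{-G}$, where $G=\tau+i\theta$ is holomorphic. Thus $e^\tau$ is the fluid speed and $\theta$ is the downward inclination of the flow. Let $\nu\ge0$ be the cube of the speed at the crest.

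**Definition.** A *wave with data $(L,h,\nu)$* is a harmonic function $\theta:R\to(0,\pi/2)$ that is $C^1$ up to the open sides of $R$, vanishes on all sides except the top, and satisfies on the top
$$\theta_\psi=\frac{\sin\theta}{w},\qquad w(s)=\nu+3\int_0^s\sin\theta .\tag{1}$$

This is Bernoulli's condition, with $w=e^{3\tau}$. It is equivalent to Nekrasov's equation
$$\theta=K(\sin\theta/w),\tag{2}$$
where $K$ is the Fourier multiplier $\tanh(h\xi)/\xi$ on odd $2L$-periodic functions. The case $h=\infty$ is deep water, $L=\infty$ gives solitary waves, and $\nu=0$ gives extreme waves. The case $L=h=\infty$ is the "inner flow" of Longuet-Higgins and Fox [15].

Put $k=\pi/L$ and $\nu_*=\tanh(kh)/k$, with $\nu_*=h$ if $k=0$.

**Theorem 1.** *For all $L,h\in(0,\infty]$ and $0\le\nu<\nu_*$ there is exactly one wave. It depends continuously on $(L,h,\nu)$, locally uniformly. There is no wave with $\nu\ge\nu_*$.*

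**Theorem 2.** *Let $0<\nu<\nu_*<\infty$. The linearisation of (2) at fixed $\nu$ is invertible on odd $2L$-periodic $C^n$ functions, with a small exponential weight if $L=\infty$. Hence these waves form one real-analytic arc parametrised by $\nu$, and no other solutions in these spaces bifurcate from it.*

Now consider deep water, $(L,h)=(\pi,\infty)$, and solitary waves, $(L,h)=(\infty,1)$. Let $c$ be the fluid speed at infinity and $F=c^{3/2}$. Then $F$ is the wave speed in units where the wavelength is $2\pi$, respectively the depth is $1$. Let $\beta=0.714\ldots$ be the positive root of
$$\beta\tanh(\pi\beta/2)=1/\sqrt3 .$$

**Theorem 3.** *(i) In both cases there are constants $A_0\ne0$ and $\varphi_0$ such that*
$$F(\nu)=F(0)+A_0\,\nu\cos(\beta\log\nu+\varphi_0)+o(\nu)\qquad(\nu\to0),$$
*and the remainder has derivative $o(1)$. So $F$ has infinitely many turning points, and infinitely many distinct waves have exactly the speed of the extreme wave.*

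*(ii) In deep water the energy $\mathcal E$ has such an expansion, with $A_1\neq0$ and $\varphi_1-\varphi_0\notin\pi\mathbb Z$. For small $\nu$ the critical points of $F$ and $\mathcal E$ are nondegenerate and interlace. The ratio of consecutive critical points of either function tends to $e^{-\pi/\beta}$.*

*(iii) In deep water, for $0<\nu<1$, the Hessian of Babenko's functional on even functions is degenerate exactly when $dF/d\nu=0$. Its Morse index equals*
$$\frac\beta\pi\log\frac1\nu+O(1)\qquad(\nu\to0),$$
*and increases by one as $\nu$ decreases through each sufficiently small critical point of $F$.*

### Previous results

Existence is due to Keady and Norbury [11], Toland [20], and Amick and Toland [4]. We use only the theorem of [11]: *a wave exists whenever $L,h<\infty$ and $0<\nu<\nu_*$.* The $120^\circ$ corner of extreme waves was established in [3, 17]. McLeod [16] studied the inner flow and showed that slopes can exceed $30^\circ$.

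To my knowledge, global uniqueness at large amplitude was known only in deep water, through Kobayashi's computer-assisted proofs [12]. They cover a bounded range of $1/\nu$ and the case $\nu=0$. Local uniqueness of that extreme wave is proved in [7].

Plotnikov [18] and Buffoni, Dancer and Toland [5] showed that the Morse index is unbounded along global branches. This gives infinitely many degenerate points, but does not decide whether they are turning points or secondary bifurcations. Kozlov and Lokharu [14] found the geometric sequence of negative eigenvalues at an extreme wave, allowing vorticity, and Kozlov [13] obtained subharmonic bifurcations in that setting. Shargorodsky [19] bounded the index between multiples of $(\log1/\nu)^{1/3}$ and $\nu^{-2/3}\log(1/\nu)$.

The expansions in Theorem 3 were derived formally in [15]. Deconinck, Dyachenko and Semenova [6] observe the interlacing numerically and note that they know of no proof of infinitely many oscillations. Part (iii) also answers a question recorded by Toland [9, §2]: every large integer is the Morse index of a Stokes wave.

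Our proofs use no computer assistance. Fixing the value at the centre is a device from uniqueness proofs for fractional equations [1, 8]. Commutator arguments were used for nonexistence of water waves in [10]. Lemma 2 is a case of an inequality of Amick [2], the variable $\Phi$ in §5 is Plotnikov's [18], and (14) is the symplectic form of [14]. We do not treat vorticity, and we do not claim that the wave height is monotone along the arc.

**Conventions.** A prime means $\partial_s$ or $d/d\zeta$. Integrals without limits, and $\langle\cdot,\cdot\rangle$, are over the top of $R$. The problem is invariant under scaling $\zeta,L,h,\nu,w$ by a common factor.

## 2. A priori estimates

The operator $K$ maps Neumann data on the top to boundary values, with zero Dirichlet data on the other sides. Its kernel is symmetric, positive and increasing in $L$ and $h$. For $L=h=\infty$ the kernel is $j(\log(s/\tilde s))$, where
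$$j(t)=\frac1\pi\log\coth\frac{|t|}2,\qquad\int_{\mathbb R}j=\frac\pi2 .$$
Bounded solutions of the homogeneous mixed problem vanish. This gives $\theta=K\tau'$, which is (2). In particular $\theta>0$ on the open top.

**Lemma 1.** *Let $r=\frac12\min(L,h)$. Every wave has the following properties.*

*(a) $\langle f,Kf\rangle\le\int f^2\theta/\tau'$. Dually, if $\nu_*<\infty$, then $\int f^2\tau'/\theta\le\langle f,K^{-1}f\rangle$ for $f\in H^1_0(0,L)$.*

*(b) With absolute constants, $C^{-1}(\nu+s)\le w\le\nu+3s$ for $s\le r$, and $|G^{(n)}|\le C_n\min(\nu+|\zeta|,r)^{-n}$ for $n\ge1$.*

*(c) If $(L,h)=(\infty,1)$, then $1<w(\infty)<\infty$ and $\theta$ decays exponentially.*

*Proof.* Part (a) is the Schur test applied to $\theta=K\tau'$.

For (b), apply (a) to the indicator of $(s/2,s)$. By domain monotonicity and scaling, the kernel is bounded below on $(s/2,s)^2$. Since $\theta/\tau'\le\pi w/2$ and $w$ increases, we get $w(s)\ge s/C$. Now reflect $\theta$ oddly in the Dirichlet sides and rescale by $\min(\nu+|\zeta|,r)$. The Neumann data in (1) become bounded, and Schauder estimates give the derivative bounds.

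For (c), first $\theta\to0$ at infinity. Indeed, if $w$ is bounded, then $\sin\theta$ is integrable and Lipschitz at infinity. If $w$ is unbounded, the Neumann data tend to zero. By (b), also $\theta'\to0$.

Suppose $w\le1$ everywhere. For large $s$ we then have $1-w\ge3\int_s^\infty\sin\theta\ge\theta^2$, so $\theta_\psi>\theta$ on the top. The function $\int_{-1}^0(1+\psi)\theta\,d\psi$ is positive and tends to zero. Its second derivative is $(\theta-\theta_\psi)|_{\psi=0}$, which is eventually negative. This is impossible.

So $w(s_0)>1$ for some $s_0$. Choose $\epsilon,\kappa>0$ small, with $\kappa\cot(\kappa(1+\epsilon))>1/w(s_0)+\epsilon$. The harmonic functions
$$e^{\pm\kappa s}\sin\big(\kappa(1+\epsilon+\psi)\big)\tag{3}$$
are barriers in $s\ge s_0$ for any Robin coefficient at most $1/w(s_0)+\epsilon$. Hence $\theta=O(e^{-\kappa s})$. ∎

**Lemma 2.** *On the top, $\theta\le\pi/4$ and $\theta'\le1/(2w)$.*

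*Proof.* The harmonic function $\tau_s=\theta_\psi$ is positive on the top and nonnegative on the other sides. It is bounded, except for possible growth $O(1/|\zeta|)$ at the crest. By Phragmén–Lindelöf it is positive in $R$. Thus $\chi=\arg G'\in(-\pi/2,\pi/2)$ is harmonic.

Put $\Omega=\chi+2\theta$ and $T=\tan\chi=\theta'/\tau'$. From $\chi_\psi=(\log|G'|)_s$, $|G'|=\tau'/\cos\chi$ and (1), we get on the top
$$\Omega_\psi-T\Omega_s=\tau'\big(T(\cot\theta-2T)-1\big).$$
If $\Omega>\pi/2$, the right side is negative. Indeed, $T(\cot\theta-2T)$ is positive only if $0<T<\frac12\cot\theta$. In that case it is below $1/2$, because $T>\cot2\theta$ gives $\cot\theta-2T<\tan\theta$. So $\Omega$ cannot attain a maximum greater than $\pi/2$ on the open top.

Suppose $\sup\Omega>\pi/2$. On the other sides $\limsup\Omega\le\pi/2$, so there is a maximising sequence $s_n$ on the top. Along it $\theta$ stays away from zero. It can therefore leave compact subsets of $(0,L)$ only if $s_n\to0$ with $\nu=0$, or $s_n\to\infty$ with $L=h=\infty$. In these cases rescale by $s_n$ and pass to a limit using Lemma 1(b). In every case we get a maximum that has just been excluded.

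Hence $-\pi/2<\Omega\le\pi/2$, and
$$(e^{2\tau}\cos2\theta)'=2e^{2\tau}|G'|\cos\Omega\ge0 .$$
The initial value is $\nu^{2/3}\ge0$, so $\theta\le\pi/4$. Also $\theta'\le\tau'\cot2\theta=\cos2\theta/(2w\cos\theta)\le1/(2w)$. ∎

## 3. Comparing two waves

**Lemma 3.** *On an interval, let $w_i>0$, $w_i'=3\sin\theta_i$, $0\le\theta_i\le\pi/4$ and $\theta_i'\le1/(2w_i)$ for $i=1,2$. Put*
$$u=\tfrac13\log(w_1/w_2),\qquad v=\theta_1-\theta_2,$$
*and let $A=(w_1-w_2)/(3u)$ be the logarithmic mean of $w_1,w_2$. There is a function $E$ with*
$$\tfrac12Au^2\le E\le C(w_1+w_2)u^2,\qquad E'\le uv .$$

*Proof.* Let $x=3u$ and $y=\tanh(x/2)=(w_1-w_2)/(w_1+w_2)$. Let
$$B=\int_0^1\cos\big(\lambda\theta_1+(1-\lambda)\theta_2\big)\,d\lambda\ge\frac1{\sqrt2},\qquad b=\frac1B-1\in[0,\tfrac12].$$
Then $9uv=(1+b)x(w_1'-w_2')$. Define
$$9E=\tfrac12(w_1-w_2)x+b\,e_1,\qquad e_1=(w_1+w_2)y^2(1-y^2).$$
The bounds on $E$ are clear. Since $\theta_i\le\frac98\sin\theta_i=\frac38w_i'$,
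$$b'\le\int_0^1\big(\lambda\theta_1+(1-\lambda)\theta_2\big)\Big(\frac\lambda{w_1}+\frac{1-\lambda}{w_2}\Big)d\lambda\le\frac{w_1'+w_2'}8\Big(\frac1{w_1}+\frac1{w_2}\Big).$$
Thus $b'e_1\le\frac12y^2(w_1'+w_2')$. Also $\partial e_1/\partial w_1=2y-y^2-4y^3+3y^4$. By symmetry in the two indices,
$$18(uv-E')\ge w_1'N(x)+w_2'N(-x),$$
where
$$N(x)=x-1+e^{-x}-y^2+2b\big[x-2y+y^2(1+4y-3y^2)\big].$$
It remains to show $N\ge0$.

For $x\ge0$ we have $x\ge2y$. So the bracket is nonnegative, and $x-1+e^{-x}\ge2y-2y/(1+y)\ge y^2$.

For $x<0$ it suffices to check $b=0$ and $b=\frac12$. For $b=0$, $N\ge x^2/2-y^2\ge0$. For $b=\frac12$, expand in $a=-y\in(0,1)$:
$$N=\frac{2a}{1-a}-4\operatorname{artanh}a+2a-4a^3-3a^4\ \ge\ 2a^2-\tfrac{10}3a^3-a^4+\frac{a^5}{1-a}.$$
The right side equals $\frac{a^2}{1-a}\big[2a(a-\frac23)^2+5a^2-\frac{56}9a+2\big]$. This is positive because $(56/9)^2<40$. ∎

We first apply this with the exact corner flow as the second solution.

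**Lemma 4.** *There are absolute constants $C$ and $\delta\in(0,1)$ such that every wave satisfies, for $\nu<s<r$,*
$$\Big|\theta-\frac\pi6\Big|+|s\theta'|+\Big|\log\frac{2w}{3s}\Big|\le C\big((\nu/s)^\delta+(s/r)^\delta\big).$$

*Proof.* Apply Lemma 3 to $(w,\theta)$ and $(3s/2,\pi/6)$. Use $t=\log s$ on a finite interval $I=[t_1,t_2]\subset[\log\nu,\log r]$. By Lemma 1(b), $u$ and its $t$-derivatives are bounded on $I$, so we may assume $|I|\ge1$. Extend $u$ continuously by constants outside $I$.

Subtract from $\theta$ the solution in the quadrant with Neumann data $\tau'1_{s<e^{t_2}}$. The difference is bounded, and extends by reflection to a harmonic function in $|\zeta|<e^{t_2}$ that is odd in $s$. It is therefore $O(e^{t-t_2})$. Since $s\tau'$ is bounded for $s\le r$ and equals $u_t+\frac13$ on $I$,
$$v=j*u_t+O(e^{t_1-t}+e^{t-t_2})\quad\text{on }I.$$

Let $M=e^{-\epsilon|t-t_0|}$, with $t_0\in I$ and $0<\epsilon\le\frac12$. The kernel $j_t=-1/(\pi\sinh t)$ is odd, so
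$$\int_{\mathbb R}Mu\,(j*u_t)\,dt=\frac12\iint j_t(t-\tilde t)\big(M(t)-M(\tilde t)\big)u(t)u(\tilde t)\,dt\,d\tilde t\le C\epsilon\int_{\mathbb R}Mu^2dt .$$
Here we used $|M(t)-M(\tilde t)|\le2\epsilon\sinh(|t-\tilde t|/2)\sqrt{M(t)M(\tilde t)}$.

On $I$, the function $\tilde E=E/s$ satisfies $u^2/C\le\tilde E\le C$ and $\tilde E_t+\tilde E\le uv$. Multiplying by $M$ and integrating gives
$$\int_IMu^2dt\le C\epsilon\int_IMu^2dt+C_\epsilon\big(M(t_1)+M(t_2)\big).$$
Fix $\epsilon$ small and absorb the first term. Interpolation with the derivative bounds shows that $u,u_t,u_{tt}$ are $O(e^{\delta(t_1-t_0)}+e^{\delta(t_0-t_2)})$ at $t_0$. Finally, $\sin\theta=\frac12e^{3u}(1+3u_t)$ gives the bounds on $\theta$ and $s\theta'$. Let $t_1\to\log\nu$ and $t_2\to\log r$. ∎

## 4. Uniqueness and nondegeneracy

Scale so that $k=1$ or $k=0$. Put $\sigma=2\sin(s/2)$ or $\sigma=s$, respectively, and $m=\sigma'/\sigma$. Then $m\ge0$ and $m'=-\sigma^{-2}$. For $\nu_*<\infty$ and $f\in H^1(0,L)$ with $f(0)=0$, define
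$$\mathcal D[f]=\int\Big(f'^2-\frac{k^2}4f^2\Big)=\int\sigma^2\big((f/\sigma)'\big)^2,\qquad\mathfrak h[f]=\frac1{\nu_*}\int f^2+\nu_*\mathcal D[f].$$

**Lemma 5.** *If $\nu_*<\infty$, every wave satisfies $\int f^2/w\le\mathfrak h[f]$.*

*Proof.* The symbol of $K^{-1}$ satisfies
$$\xi\coth h\xi\le\frac1{\nu_*}+\frac{\nu_*}3(\xi^2-k^2)$$
at the relevant frequencies. For $k=0$ this is elementary. For $k=1$ there is equality at $\xi=1,2$, and the left side is concave in $\xi^2$, so the inequality holds for all positive integers.

Apply Lemma 1(a) to $g=2\sigma'f\in H^1_0$. Since
$$\int(g'^2-k^2g^2)=4\int(\sigma\sigma')^2\big((f/\sigma)'\big)^2\le4\mathcal D[f],$$
we obtain
$$\int4\sigma'^2\Big(\frac{\tau'}\theta-\frac1{\nu_*}\Big)f^2\le\frac43\nu_*\mathcal D[f].\tag{4}$$

By Lemma 2, $(w\theta)'\le\frac12+3\theta\sin\theta\le3$. Hence
$$w\Big(\frac1{\sin\theta}-\frac1\theta\Big)\le\frac{w\theta}4\le\frac{3s}4\le\frac{3\sigma}{4\sigma'}.$$
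This rearranges to
$$\frac{4\sigma'^2}w+\sigma\sigma'\Big(\frac1w\Big)'\le4\sigma'^2\,\frac{\tau'}\theta.\tag{5}$$

Suppose the lemma fails. The potential $1/w$ has at worst a Coulomb singularity at $0$, and $1/w(\infty)<1/\nu_*$ if $L=\infty$. So the form $\mathfrak h[f]-\int f^2/w$ has an eigenvalue $-\lambda<0$. Its eigenfunction solves
$$-\nu_*\Big(f''+\frac{k^2}4f\Big)=Uf,\qquad U=\frac1w-\frac1{\nu_*}-\lambda.$$
It is $C^1$ up to $0$, with $f(0)=0$. Either $f'(L)=0$ or $f$ decays exponentially.

Put $\varrho=\sigma\sigma'$, which is $\sin s$ or $s$. Testing the equation with $f$ and with $2\varrho f'-\varrho'f$ gives
$$\int Uf^2=\nu_*\mathcal D[f],\qquad\int(\varrho U'+2\varrho'U)f^2=0 .$$
Since $2+2\varrho'=4\sigma'^2$, (5) and (4) imply
$$2\nu_*\mathcal D[f]=\int(\varrho U'+4\sigma'^2U)f^2\le\frac43\nu_*\mathcal D[f]-4\lambda\int\sigma'^2f^2 .$$
This contradicts $\mathcal D[f]\ge0$. ∎

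Call $u\in C^1(0,L)$ *admissible* if, for some $\delta>0$:

- $u(0+)=0$, and $u'$ is square integrable away from $0$;
- near $0$, $u'=O(1)$ if $\nu>0$, and $u'=O(s^{\delta-1})$ if $\nu=0$;
- if $L=h=\infty$, then $|u|+|su'|=O(s^{-\delta})$ at infinity.

**Lemma 6.** *Let $H$ be the harmonic mean of the functions $w_1,w_2$ of two waves with the same data, possibly equal. For admissible $u$,*
$$2\int m\,u\,Ku'\le\int Hu^2/\sigma^2 .$$

*Proof.* If $L=h=\infty$, the left side is $2\int_{\mathbb R}u\,(j*u_t)\,dt$. This vanishes because $j$ is even.

Otherwise put $p=u/\sigma$. We claim that
$$2\int m\,u\,Ku'=\langle p,Sp\rangle\tag{6}$$
for a nonnegative multiplier $S$.

If $k=1$, write $p=\sum_{n\ge1}p_n\sin(n-\frac12)s$ and $T_n=\tanh nh$, with $T_0=0$. Then
$$mu=\tfrac12\sum(p_n+p_{n+1})\sin ns,\qquad Ku'=\sum T_n(p_n-p_{n+1})\sin ns .$$
So (6) holds, with $S$ multiplying $p_n$ by $T_n-T_{n-1}$.

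If $k=0$, extend $p$ oddly. The Fourier transform of $Ku'$ is $-\tanh(h\xi)\,\partial_\xi\hat p$. Integration by parts gives (6), with symbol $S=h\operatorname{sech}^2h\xi$.

These computations hold for a dense class of $u'$ in $L^q+L^2$, for any $1<q<2$. Both sides of (6) are continuous on this space by the inequalities of Hardy and Young. So (6) holds for admissible $u$.

Next,
$$\frac1{T_n-T_{n-1}}=\coth h+\frac{\sinh nh\,\sinh(n-1)h}{\sinh h}\ge\coth h+n(n-1)\tanh h,$$
$$\frac{\cosh^2h\xi}h\ge\frac1h+h\xi^2 .$$
The right sides are the symbols of $\mathfrak h$. Thus $f=Sp$ satisfies $\mathfrak h[f]\le\langle p,Sp\rangle$. This also holds for $h=\infty$, when $S$ is the projection on the first mode.

Averaging Lemma 5 over the two waves gives $\int f^2/H\le\mathfrak h[f]$. Therefore
$$\langle p,Sp\rangle^2\le\int Hp^2\int f^2/H\le\langle p,Sp\rangle\int Hp^2.\qquad∎$$

**Proof of Theorem 1.** Take two waves with the same data, and let $u,v,E$ be as in Lemma 3. Then $v=Ku'$. By Lemmas 1 and 4, $u$ is admissible and $mE\to0$ at $0$. Integrating $mE'\le muv$ by parts and using Lemma 6,
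$$\int\frac{Au^2}{\sigma^2}\le2\int\frac E{\sigma^2}\le2\int muv\le\int\frac{Hu^2}{\sigma^2}.\tag{7}$$
These integrals are finite. The logarithmic mean $A$ strictly exceeds $H$ wherever $u\neq0$. Hence $u=0$, and the waves coincide.

If $k=1$, testing (2) with $\sin s$ gives $\nu<\nu_*$. For solitary waves with $\nu>0$, the same follows from $\max\theta\le h\max\tau'<(h/\nu)\max\theta$.

Finally, let the data of a sequence of waves converge to $(L,h,\nu)$, with $\nu<\nu_*$. By Lemmas 1 and 2, a subsequence converges locally smoothly to a solution of (1) with $0\le\theta\le\pi/4$. If this limit were zero, Lemma 1(a) would give $\langle f,Kf\rangle\le\nu\int f^2$ for compactly supported $f$. That contradicts $\|K\|=\nu_*$. So the limit is a wave. With the existence theorem of [11] and uniqueness, this proves existence and continuity for all the stated data. ∎

**Proposition 7.** *For any wave, if $u$ is admissible, $v=Ku'$ and $(wu)'=v\cos\theta$, then $u=0$.*

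*Proof.* By Lemma 2, $(w\cos\theta)'=\sin\theta\,(3\cos\theta-w\theta')>0$. So $E=(wu)^2/(2w\cos\theta)$ satisfies $E'\le uv$. The argument for (7) applies with $A=w/\cos\theta$ and $H=w$. ∎

**Proof of Theorem 2.** Equation (2) is analytic in $(\theta,\nu)$ in the stated spaces. Its linearisation is
$$v\mapsto v-Ku',\qquad u=\frac1w\int_0^sv\cos\theta .$$
For $L<\infty$ this is a compact perturbation of the identity. For $L=\infty$ it is a compact perturbation of $1-K/w(\infty)$, which is invertible for a small weight because $w(\infty)>h$. Proposition 7 gives injectivity, hence invertibility.

The wave depends continuously on $\nu$ in these spaces. This follows from Theorem 1, Lemma 1(b) and the barriers (3), which can be chosen locally uniformly in $\nu$. The analytic implicit function theorem completes the proof. ∎

## 5. The linearised problem

In §§5–6 we treat deep water. A dot means $\partial_\nu$, and a bar over a real function means its average over the top.

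Let $Z=X+iY=cz$, so that $Z'=ce^{-G}$ and $Z-\zeta$ is periodic. Choose the origin so that $X=0$ on $s=0$ and Bernoulli's condition reads $-2Y|Z'|^2=F^2$. Put
$$P=Q+i\Phi=\dot Z/Z',\qquad\gamma=\dot F/F .$$
Differentiating Bernoulli's condition gives, on the top,
$$\Phi_\psi-V\Phi=\gamma,\qquad V=\frac{\cos\theta}w-\theta'.\tag{8}$$

A *linear solution* is any pair $(\Phi,\gamma)$ satisfying (8), with $\gamma$ a real constant, $\Phi$ bounded and harmonic, and $\Phi_s=0$ on the vertical sides. Given one, let $P=Q+i\Phi$ be holomorphic with $Q=0$ on $s=0$, and define
$$u+iv=\tfrac23\gamma-P'+G'P=\tfrac23\gamma-(Z'P)'/Z'.\tag{9}$$
Then $v=0$ on the vertical sides. Direct computation from (1) and (8) gives, on the top,
$$wu=-\tfrac13\gamma w+Q\sin\theta-\Phi\cos\theta,\qquad(wu)'=v\cos\theta.\tag{10}$$

If $u+iv=0$, the linear solution is zero. Indeed, letting $\psi\to-\infty$ in (9) gives $\gamma=0$. Then $Z'P$ is an imaginary constant, which vanishes by (10).

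The *tangent solution* is the one obtained from $\dot Z$. For it, $u+iv=\dot G$. Since $w(0)=\nu$, (10) gives
$$\Phi(0)=-\tfrac13(1+\gamma\nu).\tag{11}$$

By Theorem 1, as $\nu\to0$ the wave converges to the extreme wave. After rescaling by $\nu$, it converges to the wave with data $(\infty,\infty,1)$. Linear solutions for the extreme wave are called *outer*. Linear solutions for $(\infty,\infty,1)$, with $\gamma=0$ and $Z=z$, are called *inner*.

Use coordinates $\zeta=-ie^{t+i\omega}$, with $0\le\omega\le\pi/2$. The function $\Psi=\Phi-\gamma\psi$ satisfies $\Psi_\omega=sV\Psi$ on the top, $\omega=\pi/2$. By Lemma 4,
$$sV=1/\sqrt3+O\big((\nu/s)^\delta+(s/r)^\delta\big).$$

**Lemma 8.** *Let $\Psi$ be harmonic on $[t_1,t_2]\times[0,\pi/2]$, with $|\Psi|\le1$ and $t_2-t_1\ge2$. One endpoint may be infinite. Let $0<d\le3/2$ and $\epsilon_d(t)=e^{d(t_1-t)}+e^{d(t-t_2)}$. Suppose $\Psi_\omega=0$ on $\omega=0$, and $|\Psi_\omega-\Psi/\sqrt3|\le\epsilon_d$ on $\omega=\pi/2$. Then there is $\alpha\in\mathbb C$, with $|\alpha|\le C_d$, such that*
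$$|\Psi-\operatorname{Re}(\alpha e^{i\beta t})\cosh\beta\omega|\le C_d\,\epsilon_d .$$

*Proof.* The eigenfunctions on the cross-section are $\cosh\beta\omega$ and $\cos\mu_n\omega$, where $\mu_n\tan(\pi\mu_n/2)=-1/\sqrt3$. Here $\mu_n\in(2n-1,2n)$ and $\mu_1>3/2$. The coefficients of $\Psi$ in this basis are bounded and satisfy
$$(y_0)_{tt}+\beta^2y_0=O(\epsilon_d),\qquad(y_n)_{tt}-\mu_n^2y_n=O(\epsilon_d).$$
Variation of constants from the midpoint, or from the infinite end, gives $y_0=\operatorname{Re}(\alpha e^{i\beta t})+O(\epsilon_d)$. Comparison gives $|y_n|\le C\epsilon_{\mu_n}+C\epsilon_d/(\mu_n^2-d^2)$. These bounds sum to $O(\epsilon_d)$ at distance at least $1$ from the ends. Near the ends the claim is trivial. ∎

So every inner solution has an *amplitude* $\alpha$ at $t=+\infty$, and every outer solution has one at $t=-\infty$. If $\alpha=0$, repeated use of Lemma 8 improves the decay rate by $\delta$ each time, up to $3/2$. With elliptic estimates, this gives
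$$|\Psi|+|\nabla_{t,\omega}\Psi|=O(e^{-3|t|/2}).\tag{12}$$

**Lemma 9.** *(a) An inner solution with $\Phi(0)=0$ is zero. (b) An outer solution with $\alpha=0$ is zero. (c) An inner solution with $\alpha=0$ is zero.*

*Proof.* (a) We have $P'=O(1/|\zeta|)$, and integrating along arcs shows that $P$ is bounded. Hence $u+iv=O(1/|\zeta|)$. By (10), $u(0)=0$ and $u$ is admissible. Since $v$ is bounded, $v=Ku'$. Apply Proposition 7.

(b) By (12), $P-\gamma\zeta=O(|\zeta|^{3/2})$ and $P'-\gamma=O(|\zeta|^{1/2})$. So
$$u+iv=\gamma(\zeta G'-\tfrac13)+O(|\zeta|^{1/2}).$$
This is bounded, and it is $o(1)$ with a power rate on the top by Lemma 4. By (10), $u$ is admissible. Apply Proposition 7.

(c) By (12), $P=O(|\zeta|^{-3/2})$. The harmonic function $f=\operatorname{Im}(\zeta P)$ vanishes on $s=0$ and satisfies $f_\psi=Vf+Q$ on the top. Therefore
$$\iint_R|\nabla f|^2-\int Vf^2=\int s\Phi Q=\tfrac12\operatorname{Im}\int_0^\infty\zeta P^2\,d\zeta=0 .$$
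For the last equality, rotate the contour to the negative imaginary axis, where $\zeta P^2d\zeta$ is real.

The positive harmonic function $\Theta=\operatorname{Im}e^G$ satisfies $\Theta_\psi=V\Theta$ on the top. By Picone's identity, applied to cut-offs of $f$, the left side above is at least $\iint\Theta^2|\nabla(f/\Theta)|^2$. So $f$ is a multiple of $\Theta$. But $f$ decays, while $\Theta$ grows like $s^{1/3}$ on the top. Hence $f=0$ and $\Phi=0$. ∎

**Lemma 10.** *Let $\nu>0$ be small. Let $(\Phi,\gamma)$ be as in the definition of a linear solution, but with right side $\gamma+f$ in (8), where $|f|\le B\nu/(\nu+s)^2$. Then*
$$\sup|\Phi|+|\gamma|\le C\big(|\Phi(0)|+B\big),$$
*with $C$ independent of $\nu$.*

*Proof.* Otherwise there is a sequence with $\nu\to0$, $\sup|\Phi|+|\gamma|=1$, $\Phi(0)\to0$ and $B\to0$. Lemma 8 on $[\log\nu,-1]$ gives
$$\big|\Psi-\operatorname{Re}(\alpha_\nu e^{i\beta t})\cosh\beta\omega\big|\le C\big((\nu/|\zeta|)^\delta+|\zeta|^\delta\big).\tag{13}$$
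By elliptic estimates, along a subsequence $\Phi(\nu\,\cdot)$ converges locally uniformly to an inner solution. Likewise $(\Phi,\gamma)$ converges, away from the crest, to an outer solution. By (13), their amplitudes are $\lim\alpha_\nu\nu^{i\beta}$ and $\lim\alpha_\nu$.

The inner limit is zero by Lemma 9(a), so $\alpha_\nu\to0$. The outer limit is then zero by Lemma 9(b). Estimate (13) controls the region in between. So $\sup|\Phi|+|\gamma|\to0$, a contradiction. ∎

## 6. Proof of Theorem 3 in deep water

**Speed.** By (11) and Lemma 10, the tangent solution stays bounded as $\nu\to0$. So (13) and the limiting argument above apply to it. Every inner limit has $\Phi(0)=-1/3$. By Lemma 9(a) this limit is unique, and by Lemma 9(c) its amplitude $\alpha_*$ is nonzero. Thus
$$\alpha_\nu=\alpha_*\nu^{-i\beta}+o(1).$$

Every phase occurs along some sequence $\nu\to0$. With Lemma 9(b), this shows that the amplitude is a real-linear bijection from outer solutions onto $\mathbb C$. Let $\mathcal M\alpha=(\gamma,\overline\Phi)$ for the outer solution with amplitude $\alpha$.

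Apply Green's formula to two outer solutions on $R\setminus\{|\zeta|<e^t\}$, and let $t\to-\infty$. Their asymptotics can be differentiated, by elliptic estimates and interpolation. We obtain
$$\pi\big(\gamma_2\overline\Phi_1-\gamma_1\overline\Phi_2\big)=\beta\operatorname{Im}(\alpha_1\bar\alpha_2)\int_0^{\pi/2}\cosh^2\beta\omega\,d\omega,\tag{14}$$
where $\bar\alpha_2$ is the complex conjugate. Hence $\mathcal M:\mathbb C\to\mathbb R^2$ is invertible. The tangent solution satisfies
$$(\gamma,\overline\Phi)=\mathcal M(\alpha_*\nu^{-i\beta})+o(1).\tag{15}$$
By dominated convergence, $F=\exp(\frac32\overline\tau)\to F(0)$. Integrating $\dot F=F\gamma$ proves (i).

**Higher derivatives.** Let $D=\nu\partial_\nu$ and $\rho=\nu+|\zeta|$. On $-1\le\psi\le0$, or on the top, write $f\prec g$ if the spatial derivatives of $f$ of each order $l\ge0$ are $O(g\rho^{-l})$. We claim that $D^nP\prec1$ and $D^n\gamma=O(1)$ for all $n$.

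For $n=0$ this follows from boundedness, Schauder estimates and $Q|_{s=0}=0$. Suppose it holds for orders below $n$. The identity $DG=\nu(\frac23\gamma-P'+G'P)$ gives $D^lG\prec\nu/\rho$, and hence $D^lV\prec\nu/\rho^2$, for $1\le l\le n$. So $(D^n\Phi,D^n\gamma)$ satisfies (8) with an extra term $f\prec\nu/\rho^2$. By (11), $D^n\Phi(0)=-\frac\nu3D^n\gamma+O(1)$. Lemma 10 and Schauder estimates complete the induction.

The remainder in (15) therefore has bounded derivatives of all orders in $\log\nu$. By interpolation these derivatives tend to zero. So (15) may be differentiated with $D$.

**Energy.** Let $\Lambda$ be the multiplier $|\xi|$, so that $X'=1+\Lambda Y$ on the top. Put $J=\overline{Y\Lambda Y}$. Bernoulli's condition gives the mean water level:
$$\overline Y+J=\overline{YX'}=-\tfrac12F^2\,\overline{\operatorname{Re}(1/Z')}=-\tfrac12F^2 .$$
Letting $\psi\to-\infty$ in $\dot Z=Z'P$ shows that $\partial_\nu\overline Y=\overline\Phi$. Hence $\dot J=-\overline\Phi-F^2\gamma$.

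The elevation $\eta=Y+F^2/2$ is a critical point of Babenko's functional [5, 9]
$$\mathcal L=\tfrac12F^2\,\overline{\eta\Lambda\eta}-\tfrac12\overline{\eta^2(1+\Lambda\eta)},$$
which is kinetic minus potential energy per unit length. So $\dot{\mathcal L}=F\dot FJ$. The total energy is $\mathcal E=F^2J-\mathcal L$, and therefore
$$\dot F=F\gamma,\qquad\dot{\mathcal E}=F^2\big((J-F^2)\gamma-\overline\Phi\big).$$
The quantities $J$ and $\mathcal E$ are continuous at $\nu=0$, because $|Z'|\le Cs^{-1/3}$ on the top.

Thus $(\dot F,\dot{\mathcal E})$ is an invertible real-linear image of $\nu^{-i\beta}$, up to an error that tends to zero together with its $D$-derivative. Its two leading components are sinusoids in $\beta\log\nu$, with nonzero amplitudes and different phases modulo $\pi$. This proves (ii).

**Morse index.** We use Plotnikov's transformation [5, 18, 19]: the substitution $\delta\eta=\operatorname{Im}(Z'P)$, which is bijective on even functions, turns the Hessian of $\mathcal L$ into $F^2\,\overline{\Phi(\Lambda-V)\Phi}$. So we count the negative eigenvalues of $\Lambda-V$ on even functions.

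For $0<\nu<1$, Proposition 7 shows that a linear solution is determined by $u(0)$. The tangent solution therefore spans all linear solutions. Hence $\Lambda-V$ has a kernel exactly when $\gamma=0$, and the kernel is then spanned by $\Phi$.

Near such a point, let $\lambda(\nu)$ be the simple eigenvalue passing through $0$. Choose its eigenfunction $\phi_\nu$ to equal $\Phi$ at that point. Pairing (8) with $\phi_\nu$ gives $\lambda\,\overline{\phi_\nu\Phi}=\gamma\,\overline{\phi_\nu}$. So at that point
$$\overline{\Phi^2}\,D\lambda=\overline\Phi\,D\gamma-\gamma\,D\overline\Phi .$$
By (15), and (14) with $\alpha_2=-i\beta\alpha_1$, the right side has a positive limit as $\nu\to0$. Thus exactly one eigenvalue becomes negative as $\nu$ decreases through each small zero of $\gamma$. By (15) and its derivative, the number of zeros between $\nu$ and a fixed small value is $\frac\beta\pi\log\frac1\nu+O(1)$. This proves (iii). ∎

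## 7. Proof of Theorem 3(i) for solitary waves

By Lemma 1(c), $F^2=w(\infty)>1$, including at $\nu=0$. By Theorem 1 the barriers (3) can be chosen uniformly for small $\nu$. So $\theta$ and $G'$ decay exponentially, uniformly in $\nu$, and $F$ is continuous at $0$.

Define $Z,P,\gamma$ as in §5. By Theorem 2, $\dot Z'$ decays exponentially, so $P$ is bounded. The bottom lies at $Y=-1-F^2/2$. We therefore add to the definition of a linear solution the condition
$$\operatorname{Im}(Z'P)=Z'\Phi=-F^2\gamma\qquad\text{on }\psi=-1.\tag{16}$$
Formulas (8)–(13) and the inner problem are unchanged. Three steps used infinite depth, and we now replace them.

*Control at infinity.* For $s\ge s_1$, with $s_1$ large and fixed, the barriers (3) apply to the Robin coefficient $V$. Together with the barrier $1+\epsilon+\psi$, they give
$$\sup_{s\ge s_1}|\Phi|\le C\Big(|\gamma|+\sup_{s=s_1}|\Phi|\Big)$$
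for every linear solution. They also show that $\Phi$ decays exponentially if $\gamma=0$.

*Lemma 9(b).* By (9) and (16), $v=0$ on the bottom, and $u+iv$ is bounded at infinity. On the top, $v_\psi=u'=(v\cos\theta-w'u)/w$. The barriers show that $v$ and $u'$ decay exponentially. So $u$ is admissible, and Proposition 7 gives $u+iv=0$.

By (9), $\operatorname{Im}(Z'P)-\frac23\gamma Y$ is then constant. By (10), it vanishes on the top. On the bottom it equals $\frac23\gamma(1-F^2)$. Hence $\gamma=0$ and $P=0$.

With these two steps, the proof of Lemma 10 for $f=0$ and the first two paragraphs of §6 apply as written. They give
$$\gamma=\ell(\alpha_*\nu^{-i\beta})+o(1),$$
where the real-linear functional $\ell$ sends $\alpha$ to the constant $\gamma$ of the outer solution with amplitude $\alpha$.

*Green's formula.* Suppose $\ell=0$. Then all outer solutions vanish on the bottom and decay exponentially. Green's formula gives (14) with left side zero, for all $\alpha_1,\alpha_2\in\mathbb C$. This is false for $\alpha_1=i$, $\alpha_2=1$.

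So $\ell\ne0$, and integrating $\dot F=F\gamma$ completes the proof. ∎
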